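\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\HH}{\mathsf H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{The isoperimetric problem on the octonionic Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the isoperimetric problem on the octonionic Heisenberg group, the H-type group of rank $8$ and corank $7$. With no symmetry or regularity assumption, the minimizers are the left translates and dilates of one cylindrically symmetric bubble. The proof compares the second fundamental form of an approximate minimizer with that of the bubble, uniformly along the canonical variation of the metric.
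\end{abstract}

\tableofcontents

\section{Introduction}

An H-type group carries a family of left-invariant Riemannian metrics $g_\ve=g_{\mathcal H}\oplus\ve^{-1}g_{\mathcal V}$, the \emph{canonical variation}, which converges to its sub-Riemannian structure as $\ve\to0$. The Ricci curvature of $g_\ve$ is not bounded below uniformly in $\ve$, so the classical comparison theorems are lost in the limit. Baudoin, Grong, Rizzi and Vega-Molino \cite{BGRV} showed that, for the distance from a point, the divergent terms cancel once the Hessian is split in a way adapted to the Clifford structure. In this way they obtained uniform Hessian and Laplacian comparison theorems on H-type foliations.

The corresponding question for hypersurfaces is the isoperimetric problem, which is not solved by such estimates even on the flat models. Minimizers exist on every Carnot group \cite{LR}, and Pansu \cite{Pansu} conjectured their shape on the Heisenberg group. After many partial results, see e.g.\ \cite{Monti,RR,Ritore}, Chen, Kao and Lien recently proved the conjecture in all dimensions \cite{CKL1,CKL2,CKL3}. The Riemannian problem on the three-dimensional group was solved in \cite{EM}.

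All these results concern corank one. On H-type groups of higher corank the sharp $L^2$ Sobolev inequality is known \cite{Yang}. For the perimeter, Franceschi and Monti \cite{FM} studied the problem among sets that are invariant under rotations of the horizontal layer, and showed that the minimizers in this class are generated by solutions of an ordinary differential equation. In corank greater than one these rotations are not all isometries, and no explicit solution of the equation is known.

\subsection*{The sharp isoperimetric inequality}

We remove the symmetry assumption on the octonionic Heisenberg group $\G=\mathbb O\times\operatorname{Im}\mathbb O$, which models the boundary of the Cayley hyperbolic plane. Its homogeneous dimension is $22$. Let $P$ be the horizontal perimeter, $|\cdot|$ the Haar measure, and let
\[
\B=\{(z,t):|t|<s(|z|)\}
\]
be the bubble of constant mean curvature given by Proposition \ref{p:bubble}.

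\begin{theorem}\label{t:main}
For every measurable $\Omega\subset\G$ with $0<|\Omega|<\infty$,
\[
P(\Omega)\ge c_*|\Omega|^{21/22},\qquad c_*=P(\B)\,|\B|^{-21/22}.
\]
Equality holds if and only if $\Omega$ is, up to a null set, a left translate of a dilate of $\B$.
\end{theorem}

In particular, the minimizer in the symmetric class of \cite{FM} is unique up to vertical translations and dilations, and it is a global minimizer. The coarea formula, and testing on large dilates of $\B$, give the following.

\begin{corollary}
The inequality $\int|\nabla_{\mathcal H}u|\ge c_*\|u\|_{L^{22/21}}$ holds for $u\in C_c^\infty(\G)$, and $c_*$ is optimal. For each $\ve>0$, $c_*$ is also the best constant in $P_\ve(\Omega)\ge c_*|\Omega|^{21/22}$, where $P_\ve$ is the perimeter of $g_\ve$ defined in Section \ref{s:group}.
\end{corollary}

Our starting point is the strategy of \cite{CKL2,CKL3}, which goes back to \cite{BdC,Wente}. One transplants the dilation speed of the model to a stable hypersurface through the Gauss map, and shows that a reconstructed centre is constant. Working on penalized Riemannian minimizers is also an idea used in \cite{CKL1,CKL2}.

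Two difficulties are new in higher corank. First, the vertical part of the normal has a direction, which turns along the hypersurface. This produces terms in the second variation that are linear in the deviation from the model, and have no sign. They must be cancelled exactly, and without vertical derivatives of the normal, which are not controlled as $\ve\to0$. We achieve this in Section \ref{s:comparison} with a system of divergence identities and explicit multipliers. Second, the remaining quadratic form depends on a profile that is not explicit. We trap the profile between explicit barriers in Appendix \ref{a:bubble}, and deduce in Appendix \ref{a:positivity} that the form is positive. Section \ref{s:limit} carries out the sub-Riemannian limit.

The cancellation uses that the rank exceeds the corank by exactly one, which is the borderline case excluded from the sharp Bonnet--Myers theorem for general H-type structures in \cite{BGRV}. We do not obtain the theorem on other H-type groups. On the seven-dimensional quaternionic group, for instance, the analogues of two of our identities are trivial.

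\section{Preliminaries: hypersurfaces in the octonionic Heisenberg group}

\subsection{The group and the canonical variation}\label{s:group}

For $t\in\operatorname{Im}\mathbb O=\R^7$, let $J_t$ be left multiplication by $t$ on $\mathbb O=\R^8$. It is skew-symmetric and $J_t^2=-|t|^2$. Write $J_1,\dots,J_7$ for the maps associated with an orthonormal basis. For each unit vector $\nu$, the vectors $\nu,J_1\nu,\dots,J_7\nu$ are an orthonormal basis of $\R^8$. The group law of $\G$ is
\[
(z,t)(z',t')=\big(z+z',(t_\alpha+t'_\alpha+\tfrac12\ip{J_\alpha z}{z'})_\alpha\big),
\]
and the dilations are $(z,t)\mapsto(az,a^2t)$. With summation over repeated indices, a left-invariant frame is
\[
T_\alpha=\partial_{t_\alpha},\qquad X_i=\partial_{z_i}+\tfrac12(J_\alpha z)_iT_\alpha,\qquad [X_i,X_j]=(J_\alpha)_{ji}T_\alpha .
\]
Horizontal vectors are identified with their components in this frame, and are differentiated componentwise. We set $\nabla_{\mathcal H}=(X_i)_i$ and $T=(T_\alpha)_\alpha$. Then $P(\Omega)$ and $P_\ve(\Omega)$ are the total variations of $\nabla_{\mathcal H}1_\Omega$ and of $(\nabla_{\mathcal H},\sqrt\ve\,T)1_\Omega$. Thus $P\le P_\ve$, and $P_\ve$ is, up to a constant factor, the perimeter of the metric $g_\ve$ for which $X_i,\sqrt\ve\,T_\alpha$ are orthonormal. We denote the corresponding measures on a hypersurface by $\mu$ and $\mu_\ve$.

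Let $\delta$ be the signed $g_\ve$-distance from a smooth oriented hypersurface $\Sigma$, let $N$ be its gradient, and put $N_H=\nabla_{\mathcal H}\delta$, $N_V=T\delta$. Then $|N_H|^2+\ve|N_V|^2=1$ and $\mu=|N_H|\mu_\ve$. Differentiating the first relation gives
\begin{equation}\label{e:normal}
N(N_H)=J_{N_V}N_H,\qquad N(N_V)=0 .
\end{equation}
The mean curvature is $H_\ve=\Delta_\ve\delta$, where $\Delta_\ve=X_iX_i+\ve T_\alpha T_\alpha$. We apply $\Delta_\ve$ to the same relation and use $\Delta_\ve N_H=\nabla_{\mathcal H}\Delta_\ve\delta+2J_\alpha\nabla_{\mathcal H}N_{V,\alpha}$. This shows that the potential $q_\ve=|\mathrm{II}|^2+\mathrm{Ric}(N,N)=-N\Delta_\ve\delta$ of the Jacobi operator is
\begin{equation}\label{e:qeps}
q_\ve=|\nabla_{\mathcal H}N_H|^2+2\ve|\nabla_{\mathcal H}N_V|^2+\ve^2|TN_V|^2-2\ip{\nabla_{\mathcal H}N_{V,\alpha}}{J_\alpha N_H}.
\end{equation}
No term of order $1/\ve$ appears.

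\subsection{The horizontal shape operator and the splitting}

Where $N_H\ne0$, the \emph{Gauss map} $(\nu,\varpi)=(N_H,N_V)/|N_H|\in\mathbb S^7\times\R^7$ does not depend on $\ve$. The tangent space of $\Sigma$ is spanned by $\nu^\perp\subset\R^8$ and the fields $E_\alpha=T_\alpha-\varpi_\alpha\nu$. We write $\nabla$ for the gradient along $\nu^\perp$ and $\top$ for the projection onto $\nu^\perp$.

Locally $\Sigma$ is the zero set of a function $\delta_0$ with $|\nabla_{\mathcal H}\delta_0|=1$. Extending $\nu=\nabla_{\mathcal H}\delta_0$ and $\varpi=T\delta_0$, we find $\nabla_\nu\nu=J_\varpi\nu$, $\nu\varpi=0$, and
\begin{equation}\label{e:structure}
\nabla_X\nu=\A X+\tfrac12(J_\varpi X)^\top\quad(X\perp\nu),\qquad
E_\alpha\nu=\nabla\varpi_\alpha-\varpi_\alpha J_\varpi\nu,\qquad E_\alpha\varpi_\beta=E_\beta\varpi_\alpha .
\end{equation}
Here $\A$ is a symmetric endomorphism of $\nu^\perp$, and $\HH=\tr\A$ is the horizontal mean curvature. The divergence with respect to $\mu$ is given by
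\[
\dv E_\alpha=-\varpi_\alpha\HH,\qquad \dv Y=\sum_X\ip{\nabla_XY}{X}-\ip{Y}{J_\varpi\nu}\quad(Y\perp\nu),
\]
where $X$ runs over an orthonormal basis of $\nu^\perp$. We put $w=|\varpi|$, $y=w/2$ and
\[
q=|\A|^2+10y^2-2\ip{\nabla\varpi_\alpha}{J_\alpha\nu}.
\]

Where $w>0$, set $\tau=\varpi/w$, $J=J_\tau$ and $\xi=J\nu$. We have the splitting
\[
\nu^\perp=\R\xi\oplus\mathcal C,\qquad I=J|_{\mathcal C}.
\]
At a given point we take $\tau$ as the last basis vector of $\R^7$, and let $\beta$ range over $1,\dots,6$. The vectors $Z_\beta=J_\beta\nu$ are then an orthonormal basis of $\mathcal C$. Define $l\in\R$, $v,n\in\mathcal C$ and $A,G\in\operatorname{End}\mathcal C$ by
\[
\A\xi=l\xi+v,\qquad \A X=AX+\ip vX\xi\quad(X\in\mathcal C),\qquad \nabla\tau_\beta=GZ_\beta+\ip n{Z_\beta}\xi .
\]
Endomorphisms carry the Hilbert--Schmidt product. Let $G^\times$ be the $\mathcal C$-component of $J_\beta GZ_\beta$. Since $J_\beta\xi=-IZ_\beta$,
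\begin{equation}\label{e:dirac}
\D:=J_\beta\nabla\tau_\beta=-(\tr G)\nu+\ip GI\xi+G^\times-In,\qquad
\nabla_X\xi=J\nabla_X\nu+G^*X\quad(X\in\mathcal C).
\end{equation}

\begin{lemma}\label{l:cross}
Let $G_3$ be the skew-symmetric and $I$-antilinear part of $G$. Then $G^\times=G_3^\times$ and $|G^\times|=2|G_3|$.
\end{lemma}
\begin{proof}
For $Y\in\mathcal C$, define $M_Y\in\operatorname{End}\mathcal C$ by $\ip{M_YZ_\beta}X=\ip{J_\beta X}Y$. Then $\ip{G^\times}Y=\ip G{M_Y}$. By the Clifford relations $M_Y$ is skew-symmetric and antilinear, and
\[
|M_Y|^2=\sum_\beta\big(|Y|^2-\ip Y{Z_\beta}^2-\ip Y{IZ_\beta}^2\big)=4|Y|^2 .
\]
Hence $Y\mapsto M_Y/2$ is an isometry onto the six-dimensional space of such maps.
\end{proof}

\subsection{The bubble}

Let $r=|z|$ and $s=|t|$, and write $C=\cos\varphi$, $S=\sin\varphi$. Consider the system
\begin{equation}\label{e:ode}
r'=-S,\qquad s'=\tfrac12rC,\qquad \varphi'=H-\frac{7C}r-\frac{3rS}s,\qquad s(0)=\varphi(0)=0,
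\end{equation}
where the prime is the derivative in a parameter $\lambda\ge0$. We use the scale-invariant quantities
\[
x=\frac{r^2S}{2s},\quad \rho=r\varphi',\quad \zeta=C-x,\quad p=\rho-x,\quad b=\frac{C-\rho}{3x},\quad k=\frac{pC}{S^2},\quad k_0=\frac{C^2}{1+C^2},
\]
and also $\gamma=r/(2s)=x/(rS)$.

\begin{proposition}\label{p:bubble}
For every $H>0$, system \eqref{e:ode} has a solution along which $\varphi$ increases to $\pi/2$, $r$ decreases to $0$ and $s$ increases to some $s_\infty<\infty$. The hypersurface $\Sigma_0$ that it generates is smooth across $\{t=0\}$. Moreover $x>0$ and
\begin{equation}\label{e:barriers}
\frac29-\frac{k_0}5\le b\le\frac29-\frac{k_0}8,\qquad \frac45k_0\le k\le k_0 .
\end{equation}
\end{proposition}

The proof is in Appendix \ref{a:bubble}. The bubble $\B$ is the region bounded by the closure of $\Sigma_0$, and changing $H$ amounts to a dilation. With a dot for $r\,d/d\lambda$, system \eqref{e:ode} gives $rH=7C+\rho+6x$ and
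\begin{equation}\label{e:dots}
\begin{gathered}
\dot\varphi=\rho,\qquad \dot x=xS(k-2),\qquad \dot\rho=S\big(6\rho-7C+6x(1-k)\big),\qquad \dot\gamma=-\gamma\Big(S+\frac{xC}S\Big),\\
\dot b=S\omega,\quad\text{where}\quad \omega=9b-2+(2-b)k .
\end{gathered}
\end{equation}
As $r\to0$ we have $C=O(r)$, hence $s_\infty-s=O(r^3)$.

On $\Sigma_0$ one has $\nu=(C+SJ)z/r$ and $\varpi=2St/(rs)$. Thus $w=2S/r$ increases from $0$ to $\infty$, with $r^2y'=\rho C+S^2$, and the Gauss map is a diffeomorphism from $\Sigma_0$ onto $\mathbb S^7\times\R^7$. Differentiating $\nu$ and $\tau=t/s$ gives, on $\Sigma_0$,
\begin{equation}\label{e:model}
rl=C+\rho,\qquad rA=C+x,\qquad v=n=0,\qquad \nabla\lambda=\xi,\qquad G=\gamma(C+SI).
\end{equation}
In particular $\HH=H$.

From now on $\lambda,r,s,\varphi,x,\dots$ are regarded as functions of $w$. \emph{They are therefore defined on any hypersurface}, by composition with its Gauss map. We write
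\[
\nabla\lambda=\lambda_\xi\,\xi+d,\qquad d\in\mathcal C .
\]

\section{Comparison with the bubble}\label{s:comparison}

\subsection{Divergence identities}

For a function $\psi$ of $\lambda$, define
\begin{align*}
\N_0(\psi)={}&\psi'\lambda_\xi+\psi(\tr G-8y),\\
\N_1(\psi)={}&\psi'\ip{\A\xi}{\nabla\lambda}+\psi\big[\ip AG+\ip vn+3y\ip GI-2y\HH\big],\\
\N_2(\psi)={}&\psi'\big(\lambda_\xi\tr G-\ip dn\big)+\psi\big[(\tr G)^2-\tr G^2-7y\tr G-\ip{\A\xi}\D-\ip{IA}G\big],\\
\N_3(\psi)={}&\psi'\big(\lambda_\xi\ip GI-\ip d{In}-\tfrac12\ip{G^\times}d\big)
+\psi\big[\tfrac32\big(\tr G\,\ip GI-\ip{G^2}I\big)+3\ip n{G^\times}\\
&+(l-\tfrac12\tr A)\tr G+\tfrac32\ip{Iv}{G^\times}-\ip vn+\ip{\tfrac12A-\tfrac32IAI}G-9y\ip GI\big],\\
\N_4(\psi)={}&\psi'\ip{G^\times}{I\,d}+\psi\big[\ip GI^2+|G^\times|^2-2\ip{G^\times}{In}-|G|^2+\tr G^2\\
&-\tr A\,\ip GI+\ip{AI+IA}G+\ip v{G^\times}+4y\tr G\big],\\
\N_5(\psi)={}&\psi'\ip{Iv}d+\psi\big[l\tr A-|v|^2-\ip{AI}{IA}+\ip{IA}G-\ip{\A\xi}\D+y\tr G+6y^2-6y'\lambda_\xi\big].
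\end{align*}
None of these expressions contains a derivative along the fields $E_\alpha$.

\begin{proposition}\label{p:div}
On any hypersurface, where $N_H\neq0$ and $w>0$, the expressions $\N_1(\psi)-\HH\,\N_0(\psi)$ and $\N_i(\psi)$, $i\ne1$, are divergences of tangent vector fields. These fields are linear in $(\psi,\psi')$ and of degree at most one in $(\A,\nabla\varpi)$.
\end{proposition}
\begin{proof}
Let $F$ be a function and $\Psi$ a field of skew-symmetric matrices on $\Sigma$, both extended to be constant along $\nu$. Then $(\Psi\nabla F)^\top=\Psi\nabla F+\ip{\nabla F}{\Psi\nu}\nu$. The commutation relations give
\[
\Psi_{ij}X_iX_jF=-\tfrac12\ip\Psi{J_\alpha}E_\alpha F,\qquad
\ip{\nabla_\nu\nabla F}X=-\ip{\nabla_X\nu}{\nabla F}+\ip{J_\alpha\nu}XE_\alpha F .
\]
Therefore
\begin{multline}\label{e:master}
\dv(\Psi\nabla F)^\top=\sum_X\ip{(\nabla_X\Psi)\nabla F}X+\big(\ip{J_\alpha\nu}{\Psi\nu}-\tfrac12\ip\Psi{J_\alpha}\big)E_\alpha F\\
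+\ip{(\HH-\A)\Psi\nu+y(2\Psi J-J\Psi)\nu}{\nabla F}.
\end{multline}
For fields $Y,Z\perp\nu$ we also have
\begin{equation}\label{e:bracket}
\dv\big((ZF)Y-(YF)Z\big)=(ZF)\dv Y-(YF)\dv Z+\ip{\nabla_YZ-\nabla_ZY}{\nabla F}+\ip{J_\alpha Y}ZE_\alpha F .
\end{equation}

First, $\N_0(\psi)=\dv(\psi\xi)$. Next put $\mathsf b=E_\beta\tau_\beta$, and apply \eqref{e:master} to the pairs $(\Psi,F)=(\psi J,\lambda)$, $(\psi J_\alpha,\tau_\alpha)$ and $(\frac12\psi[J_\alpha,J],\tau_\alpha)$, summing over $\alpha$. We obtain the divergences
\begin{align*}
D_1(\psi)&=\psi\big[-\ip\D{\nabla\lambda}-3\tau_\alpha E_\alpha\lambda+\ip{(\HH-\A)\xi}{\nabla\lambda}\big],\\
D_2(\psi)&=\psi'\ip\D{\nabla\lambda}+\psi\big[-3\mathsf b+\HH\tr G-\ip AG-\ip vn-3y\ip GI\big],\\
D_3(\psi)&=\psi'\ip\D{J\nabla\lambda}+\psi\big[|\D|^2-|G|^2-|n|^2-\HH\ip GI+\ip{AI}G+\ip v{In}-3y\tr G\big].
\end{align*}
In $D_3$ the vertical derivatives drop out, because $E_\beta\tau_{\beta'}$ is symmetric in $\beta,\beta'$ and its coefficient is antisymmetric. Let $D_4(\psi)=\dv(\psi\tau_\alpha E_\alpha)=\psi'\tau_\alpha E_\alpha\lambda+\psi(\mathsf b-2y\HH)$. Then
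\[
D_1(\psi')+D_2(\psi)+3D_4(\psi)=\HH\,\N_0(\psi)-\N_1(\psi).
\]

Now use \eqref{e:bracket} with $Y=\psi\xi$ and $F=\tau_\alpha$. For $Z=J_\alpha\nu$ we have $\dv Z=-4\varpi_\alpha$, which does not contribute. The vertical term vanishes by symmetry, and \eqref{e:dirac} gives $\N_2(\psi)$. For $Z=\frac12[J,J_\alpha]\nu$, which equals $IZ_\beta$ when $\alpha=\beta$, we have $\dv Z=-\ip{Z_\beta}\D$, and we get
\begin{multline*}
D_5(\psi)=\psi'\big(\lambda_\xi\ip GI-\ip d{In}\big)+\psi\big[(\tr G-7y)\ip GI-\ip{G^2}I+2\ip n{G^\times}\\
+l\tr G+\ip{Iv}{G^\times}-\ip vn-\ip{IAI}G-\mathsf b\big].
\end{multline*}
By \eqref{e:dirac}, $\N_3=\frac12(3D_5-D_2)$ and $\N_4=D_3-\N_2$.

Finally apply \eqref{e:master} to $(\psi\xi_iJ,\nu_i)$ and sum over $i$. Since $\xi_i\nabla\nu_i=\A\xi$, the result is
\[
\psi'\ip{Iv}d+\psi\big[-\ip{\A\xi}\D-\ip{AI-y}{IA-y+G^*}-3\ip\xi{\tau_\alpha E_\alpha\nu}+\HH l-|\A\xi|^2\big].
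\]
By \eqref{e:structure}, $\ip\xi{\tau_\alpha E_\alpha\nu}=2y'\lambda_\xi-4y^2$, so this is $\N_5(\psi)$.
\end{proof}

\subsection{The comparison identity}

The rest of this section is pointwise algebra, under the assumption $\HH=H$. We measure the deviation from \eqref{e:model} by the \emph{defect} $\Theta=(\ell,\hat A,\hat v,e,d,U,\hat n)$, where
\[
rl=C+\rho+\ell,\quad rA=C+x+\hat A,\quad rv=\hat v,\quad \lambda_\xi=1+e,\quad G=\gamma(C+SI+U),\quad n=\gamma\hat n .
\]
Then $\tr\hat A=-\ell$. Put $u_1=\tr U$ and $u_2=\ip UI$.

Let $f=rC+2sw$ be the normal speed of $\Sigma_0$ under dilations, and let $h=(f^2-r^2)/w$. The second variation will produce the integrand
\[
\mathcal J=r^2q+\big(\partial_wh-(\partial_wf)^2\big)|\nabla w|^2+hw|\nabla\tau|^2-2Hf+21 .
\]
Writing $h=4rsC+4s^2w-r^3S/2$, we find
\[
f'=S(C-\rho)+2sw',\qquad h'=4sS(C-\rho)+4s^2w'+\tfrac12r^2(4C^2+3S^2-C\rho).
\]
It follows that
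\[
\Gamma:=h'w'-(f')^2=4\rho C-\rho^2+3S^2,\qquad \Lambda:=hw\gamma^2=4xC-x^2+4S^2 .
\]
We choose the multipliers
\begin{gather*}
\Xi_1=bSC,\qquad \Xi_2=-bS\zeta,\qquad \Xi_3=\Xi_5=-bS^2,\qquad \Xi_4=\tfrac12S\big((2+b)C-x\big),\\
\psi_1=4s+r^2\Xi_1,\qquad \psi_i=2s\,\Xi_i\quad(i=2,3,4),\qquad \psi_5=r^2\Xi_5,\\
\psi_0=-2rS-r(C+\rho)\Xi_1-6r(C\Xi_2+S\Xi_3),\qquad \psi_*=rS-4sC/r .
\end{gather*}

\begin{theorem}[Comparison identity]\label{t:identity}
If $\HH=H$, then
\begin{equation}\label{e:identity}
\mathcal J=\sum_{i=0}^5\N_i(\psi_i)+\Q(\Theta),\qquad Hf-21=\N_0(\psi_*)+\mathcal L(\Theta),
\end{equation}
where $\Q$ is a homogeneous quadratic form and
\[
\mathcal L(\Theta)=(1+3bxC+6bS^2)\,e+(2C-x)\,u_1 .
\]
Moreover, there is a constant $c_0>0$, independent of $w$, such that
\begin{equation}\label{e:positive}
\Q(\Theta)-\tfrac1{21}\mathcal L(\Theta)^2\ge c_0|\Theta|^2 .
\end{equation}
\end{theorem}
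\begin{proof}
Inequality \eqref{e:positive} is proved in Appendix \ref{a:positivity}. The second identity in \eqref{e:identity} follows from $\gamma\psi_*=x-2C$, $\psi_*'=-1-3bxC-6bS^2$ and $f=r(C+2S^2/x)$.

In the first identity all terms are polynomials of degree at most two in $\Theta$. We must show that the constant and linear parts cancel.

Consider first $\mathcal J-\N_1(4s)+\N_0(2rS)$. The terms containing $syH$ cancel. At $\Theta=0$ we have $r^2q=6+(\rho-C)^2+6x(x-2C)$, and the whole expression equals
\begin{multline*}
r^2q+\Gamma+6\Lambda-2C(7C+\rho+6x)+21-2C(C+\rho)-12C(C+x)-36S^2\\
+2\rho C+12xC-18S^2=27(1-C^2-S^2)=0 .
\end{multline*}
The linear part of $r^2q$ is $2p\ell-4(\rho C+S^2)e-4xu_1$. Adding the other terms, the linear part of the expression is
\[
L_0=2p\,\ell-2(\rho-C)^2e+\big(2C(S^2-\zeta^2)+4S^2\zeta\big)u_1+2S(S^2-\zeta^2-2C\zeta)u_2 .
\]

For an arbitrary function $\Xi$ of $\lambda$, consider next
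\begin{gather*}
\N_1(r^2\Xi)-\N_0\big(r(C+\rho)\Xi\big),\qquad \N_2(2s\Xi)-\N_0(6rC\Xi),\\
\N_3(2s\Xi)-\N_0(6rS\Xi),\qquad \N_4(2s\Xi),\qquad \N_5(r^2\Xi).
\end{gather*}
At $\Theta=0$ the terms in $\Xi'$ cancel, so each expression is $\Xi$ times a function of $\lambda$. That function vanishes, since by Proposition \ref{p:div} the integral over $\Sigma_0$ is zero for every compactly supported $\Xi$. By \eqref{e:dots}, the linear parts are respectively
\begin{align*}
L_1&=\big(\dot\Xi-(2S+\tfrac{xC}S)\Xi\big)\ell-6S(\rho-C+x-xk)\Xi\,e-\tfrac{xp}S\Xi\,u_1+3x\Xi\,u_2,\\
L_2&=-5S\Xi\,\ell+6\big(\tfrac{xC^2}S+S(C+\rho)\big)\Xi\,e+\big(\dot\Xi+(\tfrac{5xC}S-7S)\Xi\big)u_1-(2C+p)\Xi\,u_2,\\
L_3&=7C\Xi\,\ell+6(S^2-pC)\Xi\,e+p\Xi\,u_1+\big(\dot\Xi+(\tfrac{7xC}S-9S)\Xi\big)u_2,\\
L_4&=4\Xi\,(S\ell+Su_1-\zeta u_2),\\
L_5&=\Xi\big((7C-p)\ell-6(\rho C+S^2)e+xu_1-\tfrac{xp}Su_2\big).
\end{align*}
Using $kS^2=pC$, the derivatives of our multipliers are
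\begin{align*}
\dot\Xi_1&=(9b-2)S^2C+(2-b)pC^2+b\rho(C^2-S^2),\\
\dot\Xi_2&=-(9b-2)S^2\zeta-(2-b)pC\zeta-bC\rho\zeta+bS^2(\rho-2x)+bxpC,\\
\dot\Xi_3&=-(9b-2)S^3-(2-b)pCS-2bSC\rho .
\end{align*}
The coefficients of $\ell,e,u_1,u_2$ in $\sum_{i=1}^5L_i(\Xi_i)$ are therefore
\begin{gather*}
2pC^2+S^2(2\zeta-6bx),\qquad 6bx(\rho-C),\\
-2C\zeta(p+3bx)+S^2(2C+4\zeta),\qquad 2S\big(S^2-C(p+3bx)-\zeta(C+\zeta)\big).
\end{gather*}
Since $3bx=C-\rho$ and $p+3bx=\zeta$, these are the coefficients of $L_0$.
\end{proof}

We record the behaviour of the multipliers at the two ends. As $w\to0$, all of them are $O(w)$ with bounded derivative, while $\psi_2,\psi_3,\psi_4$ are $O(w^2)$ with derivative $O(w)$. As $w\to\infty$, all of them are bounded, with $\psi'=O(w)$.

At a point where $\varpi=0$ and $\nabla\varpi=0$, we choose $\tau$ arbitrarily and set $\nabla\lambda=0$, $U=-\mathrm{id}$, $\hat n=0$. By continuity of the coefficients, Theorem \ref{t:identity} remains true there, with all the terms $\N_i$ equal to zero.

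\section{The sub-Riemannian limit}\label{s:limit}

By \cite{LR}, the infimum $c_*$ of $P(\Omega)|\Omega|^{-21/22}$ is positive and is attained. Fix a minimizer $\Omega$, put
\[
H=\frac{21\,P(\Omega)}{22\,|\Omega|},
\]
and take the bubble $\B$ with this value of $H$. Theorem \ref{t:main} follows if we show that $\Omega$ is a left translate of $\B$.

\subsection{Approximation along the canonical variation}

We write $\nabla^\ve$ and $\Delta_\Sigma$ for the gradient and the Laplacian induced by $g_\ve$ on a hypersurface.

\begin{lemma}\label{l:selection}
There are $\ve=\ve_j\to0$ and bounded sets $\Omega_j\to\Omega$ in $L^1$, with $P_\ve(\Omega_j)\to P(\Omega)$. The regular part $\Sigma_j$ of $\partial\Omega_j$ is smooth, carries all the perimeter, and has the following properties.
\begin{enumerate}
\item[\rm(a)] Uniformly on $\Sigma_j$, $H_\ve=H+o(1)$ and $|\Delta_\Sigma N_V+q_\ve N_V|\le o(1)(1+|N_V|)$.
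\item[\rm(b)] For every Lipschitz function $\phi$ of $N_V$,
\[
\int(q_\ve\phi^2-|\nabla^\ve\phi|^2)\,d\mu_\ve\le\frac{H^2+o(1)}{21P(\Omega)}\Big(\int\phi\,d\mu_\ve\Big)^2+o(1)\int\phi^2d\mu_\ve .
\]
\item[\rm(c)] One has $\mathrm{II}\in L^2$, and the divergence theorem holds for tangent fields in $L^2$ with integrable divergence.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose smooth functions $\chi_j$, equal to $1$ outside a compact set, with $\|\chi_j-(1-2\cdot1_\Omega)\|_{L^1}\le1/j$. Choose $\eta_j>0$ such that $\eta_j\|\chi_j\|_{C^1(g_1)}\le1/j$, and consider
\[
\mathcal F_j(F)=P_\ve(F)-c_*|F|^{21/22}+\eta_j\int_F\chi_j .
\]
The sum of the first two terms is non-negative, and $\int_F\chi_j$ differs from $|F\triangle\Omega|-|\Omega|$ by at most $1/j$. We approximate $\Omega$ in volume and perimeter by smooth bounded sets \cite{FSSC}, and then choose $\ve_j\le1/j$ small. This gives $\inf\mathcal F_j\le\eta_j(4/j-|\Omega|)$.

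A minimizing sequence $F_i$ has bounded volume and perimeter, so a subsequence converges locally. By the coarea formula we can cut $F_i$ along spheres of diverging radii, creating a perimeter that tends to zero, so that the inner parts converge in $L^1$. Discarding the outer part increases $\mathcal F_j$ by at most $o(1)$. Indeed $P_\ve\ge c_*|\cdot|^{21/22}$, the power $21/22$ is subadditive, and $\chi_j=1$ on the outer part. Hence a minimizer $\Omega_j$ exists, and
\[
P_\ve(\Omega_j)-c_*|\Omega_j|^{21/22}+\eta_j|\Omega_j\triangle\Omega|\le5\eta_j/j .
\]
This gives the stated convergence.

For fixed $j$, the set $\Omega_j$ is an almost minimizer of perimeter in a homogeneous Riemannian manifold. By the standard theory \cite{Maggi,Morgan} it is bounded, and its boundary is smooth outside a closed subset of codimension at least seven. There are cutoff functions vanishing near this subset whose Dirichlet energy tends to zero \cite[Lemma 3.1]{MR}.

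The first variation gives $H_\ve=H_j-\eta_j\chi_j$, with $H_j=\frac{21}{22}c_*|\Omega_j|^{-1/22}\to H$. Since $N_{V,\alpha}$ is the normal component of the Killing field $T_\alpha$, the function $(\Delta_\Sigma+q_\ve)N_{V,\alpha}$ is the derivative of $H_\ve$ along the tangential part of $T_\alpha$. This proves (a). For compactly supported $\phi$, the second variation gives
\[
\int\big(|\nabla^\ve\phi|^2-q_\ve\phi^2+\eta_j(N\chi_j)\phi^2\big)d\mu_\ve+\frac{H_j}{22|\Omega_j|}\Big(\int\phi\,d\mu_\ve\Big)^2\ge0 .
\]
Testing with the cutoffs gives $\mathrm{II}\in L^2$. The same cutoffs then give (c) and (b).
\end{proof}

\subsection{A uniform curvature estimate}

On $\Sigma_j$, with $\tau=N_V/|N_V|$, let
\[
\K=1+|N_V|^2+|\nabla_{\mathcal H}N_H|^2+\frac{\big|\nabla^\ve|N_V|\big|^2}{1+|N_V|^2}+|N_V|^2|\nabla^\ve\tau|^2 .
\]
The last two terms are taken to be zero on $\{N_V=0\}$, where $\nabla^\ve N_V=0$ almost everywhere.

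\begin{lemma}\label{l:apriori}
The integrals $\int_{\Sigma_j}\K\,d\mu_\ve$ are bounded for large $j$.
\end{lemma}
\begin{proof}
Take $\phi=(1+\kappa|N_V|^2)^{1/2}$ in (b), with $0<\kappa\le1$, and use (a) multiplied by $\kappa N_V$. For large $j$ we get
\[
\int\Big(q_\ve+\kappa\phi^{-2}\big|\nabla^\ve|N_V|\big|^2+\kappa|N_V|^2|\nabla^\ve\tau|^2\Big)d\mu_\ve\le M\int(1+\kappa|N_V|^2)\,d\mu_\ve,
\]
where $M$ is independent of $\kappa$. By \eqref{e:normal}, the tangential gradient of $N_V$ is its full gradient. Hence \eqref{e:qeps} gives
\begin{equation}\label{e:qlower}
q_\ve\ge|\nabla_{\mathcal H}N_H|^2-2\big|\nabla^\ve|N_V|\big|-2\sqrt6\,|N_V||\nabla^\ve\tau| .
\end{equation}
The skew-symmetric part of $\nabla_{\mathcal H}N_H$ is $\frac12J_{N_V}$, so $|\nabla_{\mathcal H}N_H|^2\ge2|N_V|^2$. Moreover
\[
2\big|\nabla^\ve|N_V|\big|\le\tfrac34\kappa\phi^{-2}\big|\nabla^\ve|N_V|\big|^2+\tfrac43|N_V|^2+\tfrac4{3\kappa}.
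\]
We bound the last term of \eqref{e:qlower} by Young's inequality, and conclude by choosing $\kappa$ so small that $M\kappa\le1/3$.
\end{proof}

\begin{lemma}\label{l:riem-sub}
Fix $W$. On $\{|N_V|\le4W\}$, as $j\to\infty$, we have $|N_H|\to1$ uniformly and
\[
|\HH-H|^2+|q_\ve-q|\le o(1)\K .
\]
For large $j$ we also have $|\A|^2+w^2+|\nabla w|^2/(1+w^2)+w^2|\nabla\tau|^2\le M\K$ on this set, with $M$ independent of $W$.
\end{lemma}
\begin{proof}
We have $(N_H,N_V)=(1+\ve w^2)^{-1/2}(\nu,\varpi)$. Differentiating along $\nu^\perp$ gives the last claim.

Let now the constants depend on $W$. Then $\ve|E_\alpha\varpi|^2=O(\K)$, and $E_\alpha\nu=O(\K^{1/2})$ by \eqref{e:structure}. The field $\nu$ decomposes as $|N_H|N-\ve|N_H|^2\varpi_\alpha E_\alpha$. Together with \eqref{e:normal}, this shows that, for unit $X\perp\nu$ and up to errors $O(\sqrt\ve\,\K^{1/2})$,
\[
XN_H=\nabla_X\nu,\qquad \nu N_H=J_\varpi\nu,\qquad XN_V=X\varpi,\qquad \nu N_V=0,\qquad \ve TN_V=0 .
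\]
Insert these in $H_\ve=X_iN_{H,i}+\ve T_\alpha N_{V,\alpha}$ and in \eqref{e:qeps}, and use (a).
\end{proof}

\subsection{The defect vanishes in the limit}

On $\Sigma_j$ we define $\Theta$ after replacing $\A$ with $\A-\frac17(\HH-H)\,\mathrm{id}$. By Lemmas \ref{l:apriori} and \ref{l:riem-sub}, on sets where $w$ is bounded this changes each term of \eqref{e:identity} by $o(1)$ in $L^1$.

\begin{proposition}\label{p:defect}
Along a subsequence, $\int_{\Sigma_j\cap\{w\le W_0\}}|\Theta|^2d\mu\to0$ for every $W_0$.
\end{proposition}
\begin{proof}
Fix $W$ large. We split $\Sigma_j$ into the \emph{core} $\{|N_V|\le W/2\}$, the \emph{shell} $\{W/2<|N_V|\le4W\}$ and the \emph{tail} $\{|N_V|>4W\}$. After passing to a subsequence, the push-forwards of $\K\mu_\ve$ by $|N_V|$ converge to a finite measure on $[0,\infty]$. Hence
\[
\theta(W):=\frac1W+\limsup_j\int_{\rm shell}\K\,d\mu_\ve\longrightarrow0\qquad\text{as }W\to\infty .
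\]
Below, $M$ denotes constants independent of $W$ and $j$, and $o(1)$ refers to $j\to\infty$.

Let $\vartheta(w)$ be a smooth cutoff, equal to $1$ on $[0,W]$ and to $0$ on $[2W,\infty)$, with $|\partial_w\vartheta|\le2/W$. Put
\[
f_W=\vartheta f+(1-\vartheta)\,2s_\infty w,\qquad h_W=(f_W^2-\vartheta r^2)/w .
\]
We use (b) with $\phi=f_W(|N_V|)$, and (a) multiplied by $h_W(|N_V|)\tau$, which is a Lipschitz function of $N_V$. Completing the square in (b) gives
\begin{equation}\label{e:stab}
\int\mathcal J_W\,d\mu_\ve\le\frac1{21P(\Omega)}\Big(\int(H\phi-21)\,d\mu_\ve\Big)^2+o(1),
\end{equation}
where, with all coefficients evaluated at $|N_V|$,
\[
\mathcal J_W=\vartheta r^2q_\ve+\big(\partial_wh_W-(\partial_wf_W)^2\big)\big|\nabla^\ve|N_V|\big|^2+h_W|N_V||\nabla^\ve\tau|^2-2H\phi+21 .
\]

On the tail the first two terms of $\mathcal J_W$ vanish, the third is non-negative, and $H\phi+21\le M\K/W$.

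On the shell we use $f-2s_\infty w=O(w^{-2})$, $\partial_wf-2s_\infty=O(w^{-3})$ and
\[
\partial_wh_W-(\partial_wf_W)^2=-(f_W/w-\partial_wf_W)^2-\partial_w(\vartheta r^2/w)=O(w^{-4}).
\]
Since $h_W\ge0$ there, \eqref{e:qlower} gives $\mathcal J_W\ge-M\K$.

On the core, $\Gamma,\Lambda>0$ (see \eqref{e:weights}), so we may replace $\nabla^\ve$ with its restriction to $\nu^\perp$. The coefficients $r^2$, $f$, $h/w$ and $\partial_wh-(\partial_wf)^2$ are continuous on $[0,W]$. Lemma \ref{l:riem-sub} then gives $\mathcal J_W\ge\mathcal J-o(1)\K$.

We now integrate the terms $\N_i(\vartheta\psi_i)$, whose coefficients are evaluated at $w$. By (c), Proposition \ref{p:div} can be integrated for multipliers with compact support in $0<w<\infty$. We have $|G|+|n|\le M|\nabla\varpi|/w$. By the orders of vanishing recorded after Theorem \ref{t:identity} and dominated convergence, it can therefore be integrated for $\vartheta\psi_i$ and $\vartheta\psi_*$ too. Thus $\int\N_i(\vartheta\psi_i)\,d\mu=0$ for $i\ne1$, $\int\N_0(\vartheta\psi_*)\,d\mu=0$, and
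\[
\int\N_1(\vartheta\psi_1)\,d\mu=\int(\HH-H)\,\N_0(\vartheta\psi_1)\,d\mu=o(1).
\]
On the shell $w'$ is comparable with $w^2$, so that $|\nabla\lambda|+|\nabla\tau|\le M\K^{1/2}/w$. The multipliers are bounded there and their derivatives are $O(w)$. Hence all these integrands are bounded by $M\K$ on the shell, and their integrals over the core are at most $M\theta(W)+o(1)$ in absolute value.

Insert \eqref{e:identity} in both sides of \eqref{e:stab}, noting that $\int\phi\,d\mu_\ve\le M$ by Lemma \ref{l:apriori}. By the Cauchy--Schwarz inequality,
\[
\int_{\rm core}\Q\,d\mu\le\frac1{21}\int_{\rm core}\mathcal L^2d\mu+M\theta(W)+o(1).
\]
We conclude by \eqref{e:positive}, letting $j\to\infty$ and then $W\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

For a non-characteristic point $\mathbf p\in\Sigma_j$, let $\mathbf x(\mathbf p)\in\Sigma_0$ be the point with the same Gauss map. Let $\Phi(\mathbf p)=\mathbf p\,\mathbf x(\mathbf p)^{-1}\in\G$, and let $\mathfrak m_j$ be the push-forward of $\mu$ by $(\Phi,\mathbf x)$.

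By lower semicontinuity and Lemma \ref{l:selection}, $P(\Omega_j)\to P(\Omega)$ and no perimeter escapes to infinity. By Lemma \ref{l:apriori}, $\int w\,d\mu$ is bounded. Hence a subsequence of $\mathfrak m_j$ converges narrowly to a measure $\mathfrak m$ on $\G\times\Sigma_0$, of mass $P(\Omega)$.

Let $X\perp\nu$ be a unit vector. Where $w$ is bounded, the derivative of the Gauss map of $\Sigma_j$ along $X$ differs from that of $\Sigma_0$ by $O(|\Theta|+|\HH-H|)$. Up to errors of this size, $d\mathbf x(X)$ is thus the left-invariant vector $X$, and $d\Phi(X)=0$.

Fix $Y_0\in\R^8$ and let $Y=Y_0^\top$, so that $\dv Y=-\ip{Y_0}{\HH\nu+J_\varpi\nu}$. Take $F_1\in C_c^\infty(\G)$ and $F_2\in C_c^\infty(\Sigma_0)$. Apply the divergence theorem on $\Sigma_j$ to $F_1(\Phi)F_2(\mathbf x)Y$, and use Proposition \ref{p:defect}. In the limit,
\[
\int F_1(\Phi)\,\dv_{\Sigma_0}(F_2Y)(\mathbf x)\,d\mathfrak m=0 .
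\]
For fixed $F_1$, this says that the density of the marginal of $F_1\mathfrak m$ on $\Sigma_0$, with respect to the perimeter measure $\mu_0$ of $\B$, is a distribution annihilated by all the fields $Y$. These fields and their brackets span $T\Sigma_0$, because the forms $\ip{J_\alpha\cdot}{\cdot}$ are linearly independent on $\nu^\perp$. As $\Sigma_0$ is connected, the density is constant. Therefore $\mathfrak m=\Pi\otimes\mu_0$ for a finite measure $\Pi$ on $\G$.

Passing to the limit in the Gauss--Green formula for $\Omega_j$, we see that $1_\Omega$ and $\int1_{\Phi\B}\,d\Pi(\Phi)$ have the same horizontal gradient. Both are integrable, so they are equal. With $m=\Pi(\G)$, it follows that
\[
m\ge1,\qquad |\Omega|=m|\B|,\qquad P(\Omega)=mP(\B).
\]
On the other hand $P(\Omega)=c_*(m|\B|)^{21/22}\le m^{21/22}P(\B)$, so $m=1$. Finally $\int|\Phi\B\cap\Omega|\,d\Pi=|\Omega|=|\B|$. Hence $\Omega=\Phi\B$, up to a null set, for $\Pi$-almost every $\Phi$. \hfill$\square$

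\appendix

\section{Construction of the bubble}\label{a:bubble}

In the appendices we write $c=C^2$, $\sigma=S^2$, $\bar x=x/C$ and $\bar\rho=\rho/C$. By definition,
\begin{equation}\label{e:relations}
\bar\rho=1-3b\bar x,\qquad (1+3b)\bar x=1-\frac{k\sigma}c,\qquad c\bar\rho=c\bar x+k\sigma,\qquad \frac\sigma c=\frac{1-2k_0}{k_0}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:bubble}]
By scaling we may take $r(0)=1$ and let $H$ vary. With $s$ as the variable, \eqref{e:ode} reads
\[
\frac d{ds}(s^6S)=\frac{2s^6}r\Big(H-\frac{7C}r\Big),\qquad \frac{dr}{ds}=-\frac{2S}{rC}.
\]
The contraction principle, applied to the integrated form, gives a smooth local solution with $r$ even and $\varphi$ odd, depending smoothly on $H$. At $s=0$ one has $x=\rho=1/(1+3b)$ and $H=7+7x$. We can thus use $b_0=b(0)\in[\frac{11}{90},\frac{23}{144}]$ as the parameter. This is the interval allowed by \eqref{e:barriers} at $\varphi=0$.

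From \eqref{e:dots} we obtain
\[
\dot k=\frac{xC}S(7-21b-9k)-kS(1+2k+\bar\rho),\qquad \dot k_0=-2S\bar\rho\,k_0(1-k_0).
\]
Since $k$ is smooth and even, $k(0)=\frac79(1-3b_0)\in(\frac25,\frac12)$. So $k$ starts strictly between its two barriers. As long as \eqref{e:barriers} holds, \eqref{e:relations} gives $\bar x>0$ and $\frac35\le\bar\rho\le1$.

We claim that $k$ cannot reach its barriers while $b$ stays between its own. At a point where $k=\kappa k_0$,
\[
\frac{\dot k-\kappa\dot k_0}{Sk_0}=\bar x\,\frac{7-21b-9k}{1-2k_0}-\kappa\big[(1-\bar\rho)(1-2k_0)+2(1+\kappa)k_0\big].
\]
For $\kappa=1$ we have $7-21b-9k\le\frac73(1-2k_0)$ and $\bar x\le\frac{60}{41}k_0$. The right-hand side is then at most $(\frac{140}{41}-4)k_0<0$. For $\kappa=\frac45$ we have $7-21b-9k\ge\frac73(1-2k_0)$ and $1-\bar\rho\le\frac23\bar x$. The right-hand side is then at least
\[
\frac{1+8k_0}{\frac{25}3-\frac{15}8k_0}\Big(\frac95+\frac{16}{15}k_0\Big)-\frac{72}{25}k_0 ,
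\]
which is positive because $27-128k_0+209k_0^2>0$. This proves the claim.

At a point where $b=\frac29-k_0/\kappa$,
\[
\frac{\dot b+\dot k_0/\kappa}{Sk_0}=-\frac9\kappa+(2-b)\frac k{k_0}-\frac2\kappa\bar\rho(1-k_0).
\]
For $\kappa=5$ this is at most $-1.8+1.878-0.12<0$. For $\kappa=8$ it is at least $-1.125+1.422-0.25>0$. Both bounds hold up to $\varphi=0$. Hence $b$ leaves its strip whenever it touches the boundary. The sets of $b_0$ for which it leaves through the lower side and through the upper side are relatively open and disjoint, and each contains an endpoint of the interval. Some $b_0$ therefore belongs to neither set.

For this solution $\frac35C\le\dot\varphi\le C$. It exists for all values of the time $\int d\lambda/r$, and $\varphi$ increases to $\pi/2$. Since $\dot r=-Sr$ and $\dot s=r^2C/2$, we get $r\to0$ and $s_\infty<\infty$.
\end{proof}

\section{Positivity of the quadratic form}\label{a:positivity}

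We prove \eqref{e:positive}. Throughout, $c+\sigma=1$, and decimal constants are rounded in the safe direction.

\subsection{The form and its coefficients}

Collecting the quadratic terms of $\mathcal J-\sum\N_i(\psi_i)$ gives
\begin{align*}
\Q={}&\ell^2+2|\hat v|^2+|\hat A|^2+\Gamma(e^2+|d|^2)+\Lambda(|U|^2+|\hat n|^2)-\beta_1(\ell e+\ip{\hat v}d)-\alpha_1(\ip{\hat A}U+\ip{\hat v}{\hat n})\\
&+\beta_2(eu_1-\ip d{\hat n})+\alpha_2(u_1^2-\tr U^2)+\beta_3\big(eu_2-\ip d{I\hat n}-\tfrac12\ip{U^\times}d\big)\\
&+\alpha_3\big(\tfrac32(u_1u_2-\ip{U^2}I)+3\ip{\hat n}{U^\times}\big)-\beta_4\ip{U^\times}{I\,d}+\beta_5\ip{I\hat v}d\\
&-\alpha_4\big(u_2^2+|U^\times|^2-2\ip{U^\times}{I\hat n}-|U|^2+\tr U^2\big)-\Xi_4\big(\ell u_2+\ip{\hat AI+I\hat A}U+\ip{\hat v}{U^\times}\big)\\
&+b\sigma\big(\tfrac32\ell u_1+\tfrac32\ip{I\hat v}{U^\times}-\ip{\hat v}{\hat n}+\ip{\tfrac12\hat A-\tfrac32I\hat AI}U-\ell^2-|\hat v|^2-\ip{\hat AI}{I\hat A}\big)\\
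&-bSC\big(\ell u_2+\ip{\hat v}{U^\times-I\hat n}\big)+bS(x-\zeta)\ip{I\hat A}U .
\end{align*}
The coefficients are
\[
\alpha_1=2+bc\bar x,\qquad \alpha_2=bc\bar x(1-\bar x),\qquad \alpha_3=b\bar xSC,\qquad \alpha_4=\tfrac12c\bar x(2+b-\bar x),
\]
and, by \eqref{e:dots} and \eqref{e:relations},
\begin{align*}
\beta_1&=\psi_1'/r=C\big[2+bc\bar\rho+\sigma(\omega-2b-b\bar\rho)\big],\\
\beta_2&=-\gamma\psi_2'=C\big[2\alpha_2+\sigma\big((1-\bar x)(\omega+bk)+b(\bar x(2-k)-\bar\rho)\big)\big],\\
\beta_3&=-\gamma\psi_3'=S\big[3bc\bar x+\sigma(\omega+2bk)\big],\\
\beta_4&=\gamma\psi_4'=2C\alpha_4+\tfrac12C\sigma Z,\qquad Z=(2+b)(k-\bar\rho)+2\bar x(1-k)+\omega,\\
\beta_5&=-\psi_5'/r=S\big[2bc\bar x+\sigma(\omega-2b+2bk)\big].
\end{align*}

From \eqref{e:barriers} and \eqref{e:relations} we have $2k_0\le(1+3b)\bar x\le(1+8k_0)/5$, with $c/2\le k_0\le1/2$. Consequently
\begin{gather*}
\tfrac{11}{90}\le b\le\tfrac29-\tfrac c{16},\qquad bC\le0.16,\qquad b\bar x\le\tfrac19,\qquad \tfrac23\le\bar\rho\le1,\qquad -0.38k_0\le\omega\le0.76k_0,\\
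0.676c\le\frac{48c}{40+31c}\le\bar x\le\frac{30}{41},\qquad c\bar x\ge0.66c-0.3\sigma,\qquad (1-\bar x)k_0\le0.21 .
\end{gather*}
The bound on $b\bar x$ reduces to $16.75k_0-9k_0^2\le19/3$, and the bound on $c\bar x$ reduces to $18.24c^2-29.1c+12\ge0$.

For the diagonal terms we obtain
\begin{equation}\label{e:weights}
\begin{gathered}
\Gamma\ge2.22c+3\sigma,\qquad \Lambda\ge2.19c+3\sigma,\\
\Lambda-2\alpha_4\ge1.2c+3.4\sigma,\qquad \Lambda-4\alpha_4\ge0.21c+3.6\sigma .
\end{gathered}
\end{equation}
Indeed $\Gamma=c\bar\rho(4-\bar\rho)+3\sigma$. For $\Lambda=c\bar x(4-\bar x)+4\sigma$, distinguish $\bar x\le0.68$ from $\bar x\ge0.68$. Finally $\Lambda-2\alpha_4=c\bar x(2-b)+4\sigma$ and $\Lambda-4\alpha_4=c\bar x^2-2bc\bar x+4\sigma$, and we use $\bar x^2\ge1.32\bar x-0.66^2$.

For the other coefficients, direct substitution gives
\begin{gather*}
2\le\alpha_1\le2+\tfrac c9,\quad 0\le\alpha_2\le\tfrac19(0.34c+0.3\sigma),\quad 0\le\alpha_3\le\tfrac19SC,\quad 0\le\alpha_4\le0.52c,\quad 0\le\Xi_4\le0.75S,\\
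0\le\beta_1\le2.16C,\qquad |\beta_2|\le0.08c+0.42\sigma,\qquad |\beta_3|\le0.39S,\qquad |\beta_5|\le0.46S,\\
|Z|\le2.23,\qquad |\beta_4|\le C(1.04c+1.12\sigma).
\end{gather*}
Here we used the following intermediate bounds.
\begin{itemize}
\item For $\Xi_4$: $C(2+b-\bar x)\le C(2.223-0.738c)\le1.5$.
\item For $\beta_1$: $\omega-2b-b\bar\rho\le0.055$.
\item For $\beta_2$: the factor multiplying $\sigma$ lies in $[-0.31,0.35]$.
\item For $\beta_3$: $c/3+1.205\,c\sigma/(1+c)\le0.39$.
\item For $\beta_5$: $|\omega-2b+2bk|\le0.46$.
\end{itemize}
We also set $\tilde\alpha=\alpha_1+b\sigma\le2.112c+2.223\sigma$. Then
\begin{equation}\label{e:cancel}
|C\beta_1-\tilde\alpha|=\sigma\big|2+b+bc(\bar x-k)+c(2b+b\bar\rho-\omega)\big|\le3.01\sigma .
\end{equation}

\subsection{The four blocks}

Decompose $\hat A$ and $U$ into their $I$-linear and antilinear, symmetric and skew-symmetric parts:
\[
\hat A=-\tfrac\ell6+A_8+A_6,\qquad U=\tfrac{u_1}6+\tfrac{u_2}6I+U_8+IV_8+U_6+U_3 .
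\]
Here $A_8,U_8,V_8$ are symmetric, linear and traceless, $A_6,U_6$ are symmetric and antilinear, and $U_3$ is skew-symmetric and antilinear. By Lemma \ref{l:cross}, $\hat u=U^\times/2$ satisfies $|\hat u|=|U_3|$. The form $\Q-\mathcal L^2/21$ splits into four independent blocks. In each block we obtain strict inequalities between continuous functions of $\sigma\in[0,1]$, which gives the uniform constant $c_0$.

\paragraph{The block $(A_6,U_6)$.}
The diagonal coefficients are $1+b\sigma\ge1$ and $\Lambda-\alpha_2\ge2.15$. The mixed term is at most $(\tilde\alpha+bSC)|A_6||U_6|\le2.39|A_6||U_6|$, and $2.39^2<4\cdot2.15$.

\paragraph{The block $(A_8,U_8,V_8)$.}
This block is
\begin{multline*}
(1-b\sigma)|A_8|^2+(\Lambda-\alpha_2)|U_8|^2+(\Lambda+\alpha_2+2\alpha_4)|V_8|^2-3\alpha_3\ip{U_8}{V_8}\\
-(\alpha_1-2b\sigma)\ip{A_8}{U_8}+\big(bS(x-\zeta)-2\Xi_4\big)\ip{A_8}{V_8}.
\end{multline*}
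After absorbing $\ip{U_8}{V_8}$, the coefficients of $|U_8|^2$ and $|V_8|^2$ are at least $2.06+0.81\sigma$ and $2.1$. The last two coefficients are at most $2.12$ and $1.66S$ in absolute value. Completing the squares leaves $|A_8|^2$ multiplied by at least
\[
1-0.223\sigma-\frac{1.124}{2.06+0.81\sigma}-0.329\sigma\ \ge\ 0.454-0.398\sigma>0 .
\]

\paragraph{The block $(\hat v,d,\hat n,\hat u)$.}
Write $i$ for $I$. This block is
\begin{multline*}
(2-b\sigma)|\hat v|^2+\Gamma|d|^2+\Lambda|\hat n|^2+(\Lambda+\alpha_2-2\alpha_4)|\hat u|^2\\
+\ip{\kappa_0\hat v}{\hat u}+\ip{\kappa_1d}{\hat n}+\ip{\kappa_2\hat v+\kappa_3\hat u}d+\ip{\kappa_4\hat v+\kappa_5\hat u}{\hat n},
\end{multline*}
with
\begin{gather*}
\kappa_0=-2(bSC+\Xi_4)+3ib\sigma,\qquad \kappa_1=-\beta_2+i\beta_3,\qquad \kappa_2=-\beta_1+i\beta_5,\\
\kappa_3=-\beta_3+2i\beta_4,\qquad \kappa_4=-\tilde\alpha-ibSC,\qquad \kappa_5=6\alpha_3-4i\alpha_4 .
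\end{gather*}
Since $|\kappa_1|\le0.08+1.3\sigma$, absorbing its term leaves coefficients at least $2.15$ for $|d|^2$ and $|\hat n|^2$. We complete the squares in $d$ and $\hat n$, using
\[
|\kappa_0|\le1.94S,\qquad |\kappa_2|^2+|\kappa_4|^2\le9.13c+5.19\sigma,\qquad |\kappa_3|^2+|\kappa_5|^2\le8.66c+0.16\sigma .
\]
The real part of $\kappa_2\bar\kappa_3+\kappa_4\bar\kappa_5$ is
\[
\beta_1\beta_3+2\beta_4\beta_5-6\tilde\alpha\alpha_3+4bSC\alpha_4,
\]
which is at most $3.69S$ in absolute value. Its imaginary part is
\[
4\alpha_4(C\beta_1-\tilde\alpha)+\beta_1C\sigma Z-\beta_3\beta_5-6bSC\alpha_3 .
\]
By \eqref{e:cancel} and $cS\le0.385$, this is at most $11.08c\sigma+0.29\sigma\le4.56S$ in absolute value. Hence the modulus is at most $5.87S$, and what remains of the block is at least
\[
0.93|\hat v|^2+(0.19c+3.38\sigma)|\hat u|^2-3.31S|\hat v||\hat u| .
\]
This is positive definite because $3.31^2<4\cdot0.93\cdot3.38$.

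\paragraph{The block $(\ell,e,u_1,u_2)$.}
Put $a_i=u_i/\sqrt6$. This block of $\Q$ is
\begin{multline*}
\tfrac76(1-b\sigma)\ell^2+\Gamma e^2+(\Lambda+5\alpha_2)a_1^2+(\Lambda+\alpha_2-4\alpha_4)a_2^2-\beta_1\ell e+\tfrac{\alpha_1+7b\sigma}{\sqrt6}\,\ell a_1\\
+\sqrt6\,\beta_2ea_1+\sqrt6\,\beta_3ea_2+6\alpha_3a_1a_2-\sqrt6\big(\tfrac16bSC(5+2\bar x)+\tfrac23\Xi_4\big)\ell a_2 .
\end{multline*}
The coefficients of $e$ and $u_1$ in $\mathcal L$ are positive, and are at most $\frac43c+\frac73\sigma$ and $1.325$ respectively. By the Cauchy--Schwarz inequality,
\[
\tfrac1{21}\mathcal L^2\le(0.26c+0.79\sigma)e^2+0.75a_1^2 .
\]
We subtract this and absorb the term $ea_1$. The coefficients of $e^2$ and $a_1^2$ are then at least $1.86c+1.69\sigma$ and $1.34c+1.73\sigma$. The coefficients of $\ell e$, $\ell a_1$, $ea_2$, $a_1a_2$, $\ell a_2$ are at most, in absolute value,
\[
2.16C,\qquad 0.863c+1.452\sigma,\qquad 0.956S,\qquad \tfrac23SC,\qquad 1.65S .
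\]
Completing the squares in $e$ and $a_1$ lowers the coefficient of $\ell^2$ by at most $0.628c+0.064\sigma$ and $0.139c+0.305\sigma$ respectively. It lowers that of $a_2^2$ by at most $0.22\sigma$, and raises the bound for $\ell a_2$ by at most $0.9SC$. Using $C\le1-\sigma/2$, what remains is at least
\[
(0.39+0.14\sigma)\ell^2+(0.21+3.17\sigma)a_2^2-S(2.55-0.45\sigma)|\ell a_2| .
\]
This is positive definite, because
\[
4(0.39+0.14\sigma)(0.21+3.17\sigma)-\sigma(2.55-0.45\sigma)^2\ge0.32-1.45\sigma+3.8\sigma^2>0 .
\]
This completes the proof of \eqref{e:positive}. \hfill$\square$

\end{document}
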